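\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem*{summary}{Abstract}

\def\R{{\mathbb R}}
\def\F{{\mathcal F}}
\def\vol{\mathrm{vol}}
\def\dv{\operatorname{div}}
\def\eps{\varepsilon}

\title{Integration of Liouville pairs of contact structures on three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{summary}
A positive pair of contact structures on a closed three-manifold determines a continuous plane field $\lambda$. We prove that for every Liouville pair, $\lambda$ is uniquely integrable. Its integral foliation is of class $C^{1+\kappa}$ for some $\kappa>0$ and depends continuously on the pair. This answers a question of Massoni, without the genericity assumption made in the question. Conversely, every foliation of this class without invariant transverse measure is obtained in this way up to isotopy, and the same is true in families. We deduce a stability theorem for the Frobenius equation.

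\smallskip\noindent
\textit{Keywords}: contact structure, Liouville pair, taut foliation, unique integrability

\noindent
\textit{AMS codes}: 57R17, 57R30, 37D30.
\end{summary}

\section{Introduction}

Let $\xi_+$ and $\xi_-$ be contact structures of opposite signs on a closed three-manifold, both positively transverse to one vector field. When they are pushed by a flow directing $\xi_+\cap\xi_-$, they converge to a plane field $\lambda$. This was found by Mitsumatsu~\cite{Mi} and Eliashberg--Thurston~\cite{ET} for transverse structures. It was extended by Colin and Firmo~\cite{CF} to pairs in normal form along their tangencies, and by Massoni~\cite{Ma1} to all pairs. The field $\lambda$ is in general not Lipschitz, and its integral surfaces may branch. Colin and Firmo therefore had to assume unique integrability in order to obtain a foliation. Massoni showed that when one of the structures is tight, $\lambda$ is a limit of $C^0$ foliations; this has since been used with Zung to study boundary slopes~\cite{MZ}. These foliations have no transverse regularity, however, and they depend on many choices (see~\cite{Ma2}).

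The present article shows that these difficulties disappear for \emph{Liouville pairs}. Such pairs approximate every smooth foliation without invariant transverse measure, by work of Zung~\cite{Zu}, and hence every smooth taut foliation of a rational homology sphere. Massoni proved that $\lambda$ is uniquely integrable for a Liouville pair whose flow has no zero, or only sources, and asked whether this holds for a generic Liouville pair~\cite[\S1.2.1]{Ma1}. We prove it for all of them, and for the larger class of \emph{expanding} pairs. Moreover, the integral foliation is of class $C^{1+\kappa}$ and varies continuously with the pair (Theorem~\ref{t:main}). For flows without zeros, differentiability of the holonomy goes back to Hirsch and Pugh~\cite{HP} in the Anosov setting, and was extended by Hozoori~\cite{Ho}. The main work here concerns the zeros. They cannot be avoided when the Euler class is nonzero, and we allow them to be arbitrarily degenerate.

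The proof compares two nearby integral surfaces. Their distance is easy to control along the flow, but not across it. Pushing a transverse arc backwards makes it thin compared with this distance, but tears it apart when it meets a saddle. We show that a tear leaves only two arcs to be dealt with, and that both can be made much smaller than the original one. The bookkeeping is inspired by the growth lemma for billiards~\cite{CM}.

Adapting Zung's construction, we then show that every $C^{1+\kappa}$ foliation without invariant transverse measure comes from a Liouville pair, up to isotopy and in families (Theorem~\ref{t:converse}). Deformations of these foliations are thus governed by an open condition on pairs of $1$-forms. In particular, near such a foliation the equation $\alpha\wedge d\alpha=0$ is stable, and compact families of nearby smooth foliations can be contracted through taut foliations (Theorem~\ref{t:stable}). By contrast, the general paths of foliations constructed by Eynard-Bontemps~\cite{EB} go through Reeb components.

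We take the existence of complete integral surfaces from~\cite{Ma1}. We do not treat pairs that are not expanding, and we prove nothing about which manifolds carry taut foliations.

\section{Pairs of contact structures}

\subsection{Contact structures and foliations}

Throughout, $V$ is a closed oriented three-manifold with a Riemannian metric and a volume form $\vol$. For a $3$-form $\Omega$, we write $[\Omega]$ for the function $\Omega/\vol$. Plane fields are cooriented. An object is \emph{of class $C^{1+}$} if it is of class $C^{1+\nu}$ for some $\nu>0$.

A positive (resp.\ negative) \emph{contact structure} is the kernel of a $C^{1+}$ form $\alpha$ with $[\alpha\wedge d\alpha]>0$ (resp.\ $<0$). A foliation is of class $C^{1+\kappa}$ if it is locally defined by $C^{1+\kappa}$ submersions to $\R$. Its tangent field is then \emph{uniquely integrable}: these submersions are constant along every $C^1$ curve tangent to it. If an exact $2$-form is positive on the leaves, then the foliation is taut and has no invariant transverse measure~\cite{Su}.

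A \emph{family} of forms or of foliations is indexed by a compact metric space and is continuous in some $C^{1+\nu}$ topology. For foliations, this refers to the local submersions. By interpolation, it is enough to be continuous in the $C^1$ topology and bounded in some $C^{1+\nu}$ norm. A \emph{homotopy} is a family with an additional parameter in $[0,1]$.

\subsection{Pairs}

A \emph{positive pair} $(\xi_+,\xi_-)$ consists of a positive and a negative contact structure, both positively transverse to a smooth vector field $Z$. We normalize their equations by $\alpha_\pm(Z)=1$ and set
\[
\gamma=\alpha_+-\alpha_-,\qquad \alpha_s=\alpha_-+s\gamma,\qquad f_\pm=\pm[\alpha_\pm\wedge d\alpha_\pm]>0 .
\]
Define a vector field $X$ by $i_X\vol=\alpha_+\wedge\alpha_-=\gamma\wedge\alpha_s$, and let $\phi_t$ be its flow. This field vanishes on the set $\Delta$ where $\xi_+=\xi_-$, and it directs $\xi_+\cap\xi_-$ elsewhere. We have $\gamma=i_Xi_Z\vol$.

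For a constant $s$, put
\[
P(\cdot,s)=-[\alpha_s\wedge d\alpha_s],\qquad
\rho(\cdot,s)=-[\gamma\wedge d\alpha_s],\qquad
c(\cdot,s)=[\alpha_s\wedge d\gamma].
\]
Then $\partial_sP=\rho-c$ and $\dv X=\rho+c$. Every $2$-form $\Omega$ satisfies $i_X\Omega=[\alpha_s\wedge\Omega]\gamma-[\gamma\wedge\Omega]\alpha_s$. Hence
\begin{equation}\label{e:lie}
\mathcal L_X\alpha_s=\rho\,\alpha_s-P\gamma,\qquad
\mathcal L_X\gamma=c\,\gamma-[\gamma\wedge d\gamma]\,\alpha_s .
\end{equation}
The first identity shows that $d\phi_t$ carries the plane $\ker\alpha_{s(0)}$ at $x$ to the plane $\ker\alpha_{s(t)}$ at $\phi_tx$, whenever
\begin{equation}\label{e:riccati}
\dot s=P(\phi_tx,s).
\end{equation}

The next proposition is a quantitative version of the construction of $\lambda$ in \cite{CF,Ma1}.

\begin{proposition}\label{p:lambda}
There is a H\"older function $u:V\to(0,1)$ that solves \eqref{e:riccati} along every orbit. The plane fields $(\phi_t)_*\xi_\pm$ converge uniformly to $\lambda=\ker\alpha_u$ as $t\to+\infty$. Write $\rho(x)=\rho(x,u(x))$ and $c(x)=c(x,u(x))$. Then:
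\begin{enumerate}
\item[\rm(a)] $\gamma(d\phi_t w)=\exp\big(\int_0^tc(\phi_rx)\,dr\big)\,\gamma(w)$ for $w\in\lambda(x)$;
\item[\rm(b)] there are $\delta,C>0$ such that $\int_0^t(c-\rho)(\phi_rx)\,dr\ge\delta t-C$ for all $x$ and $t\ge0$;
\item[\rm(c)] every $C^1$ function $s:V\to[\frac14,\frac34]$ satisfies $\|s-u\|_\infty\le C\|\alpha_s\wedge d\alpha_s\|_\infty$.
\end{enumerate}
\end{proposition}

\begin{proof}
We have $P=f_-(1-s)^2-f_+s^2+f_0\,s(1-s)$ for some function $f_0$. So there is a compact interval in $(0,1)$ that every solution of \eqref{e:riccati} starting in $[0,1]$ enters within time $1$ and never leaves. In the variable $v=\log\frac{s}{1-s}$, the equation reads
\[
\dot v=f_-e^{-v}-f_+e^{v}+f_0 .
\]
The derivative of the right side with respect to $v$ is $-D$, where
$D=f_-e^{-v}+f_+e^v\ge2\sqrt{f_+f_-}$.
Any two of these solutions therefore approach each other at a uniform exponential rate.

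Let $u_t(x)$ be the value at time $0$ of the solution equal to $0$ at time $-t$. The functions $u_t$ converge to an invariant function $u$, with $|u_t-u|\le Ce^{-\delta t}$. Starting from $1$ gives the same limit. If the pair is $C^{1+\nu}$, Gronwall's lemma gives $|u_t(x)-u_t(y)|\le Ce^{Ct}d(x,y)^\nu$. Taking for $t$ a small multiple of $\log(1/d(x,y))$ shows that $u$ is H\"older.

Assertion (a) follows from \eqref{e:lie}. Computing $\partial_sP$ along $u$ gives
\begin{equation}\label{e:dom}
c-\rho=D-X\cdot\log\big(u(1-u)\big),
\end{equation}
which proves (b). Finally, when $s$ is a function, $[\alpha_s\wedge d\alpha_s]=X\cdot s-P(\cdot,s)$. So the bounded function $w=v(s)-v(u)$ satisfies $X\cdot w=-D'w+O(\|\alpha_s\wedge d\alpha_s\|_\infty)$ with $D'\ge2\sqrt{f_+f_-}$. This proves (c).
\end{proof}

We call a positive pair \emph{expanding} if there are $\delta,C>0$ such that
\begin{equation}\label{e:exp}
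\int_0^tc(\phi_rx)\,dr\ge\delta t-C\qquad\text{for all }x\in V,\ t\ge0 .
\end{equation}
Equivalently, the integral is positive everywhere for one value of $t>0$. The proof above shows that $u$ and $c$ depend continuously on the pair in the $C^1$ topology. So the condition is $C^1$-open, and its constants are locally uniform.

A pair of contact structures of opposite signs is a \emph{Liouville pair} if it has equations $\eta_\pm$ such that $d(e^r\eta_+-e^{-r}\eta_-)$ is symplectic on $\R\times V$. The form $e^r\eta_++e^{-r}\eta_-$ then never vanishes, so the pair is positive. Expanding the square of the $2$-form and minimizing over $r$, we see that the condition amounts to
\begin{equation}\label{e:liouville}
[d(\eta_+\wedge\eta_-)]+2\sqrt{-[\eta_+\wedge d\eta_+]\,[\eta_-\wedge d\eta_-]}>0 .
\end{equation}

\begin{lemma}\label{l:exact}
Liouville pairs are expanding. For an expanding pair, some exact $2$-form is positive on $\lambda$.
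\end{lemma}

\begin{proof}
Write $\eta_+\wedge\eta_-=k\,\alpha_+\wedge\alpha_-$, where $k=\eta_+(Z)\eta_-(Z)$. Then \eqref{e:liouville} says that $\dv X+X\cdot\log k+2\sqrt{f_+f_-}>0$. Together with $\dv X=c+\rho$ and \eqref{e:dom}, this gives $2c+X\cdot\log(ku(1-u))>0$, and \eqref{e:exp} follows.

For an expanding pair, choose $T>0$ and a smooth function $c'\le c$ with $\int_0^Tc'\circ\phi_t\,dt>0$. The function $g=\frac1T\int_0^T(T-t)\,c'\circ\phi_t\,dt$ satisfies $c+X\cdot g>0$, and
$[\alpha_u\wedge d(e^g\gamma)]=e^g(c+X\cdot g)$.
\end{proof}

A \emph{complete integral surface} is a $C^1$ immersion of a surface without boundary that is tangent to $\lambda$ and complete for the induced metric. We use the following result.

\begin{theorem}[Massoni {\cite[\S1.2.1]{Ma1}}]\label{t:massoni}
For a smooth positive pair in which one structure is tight, $\lambda$ is tangent to a branching foliation in the sense of \cite{BI}. In particular, every point of $V$ lies on a complete integral surface.
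\end{theorem}

This applies to every smooth expanding pair. Indeed, for $t$ large, the $2$-form of Lemma~\ref{l:exact} is positive on both $(\phi_t)_*\xi_+$ and $(\phi_t)_*\xi_-$. These structures are therefore weakly semi-fillable, hence tight \cite{ET,Ma2}.

\section{Expanding pairs of contact structures}

\begin{theorem}\label{t:main}
Let $(\xi_+,\xi_-)$ be an expanding pair on $V$, for instance a Liouville pair. Then $\lambda$ is uniquely integrable. Its integral foliation is of class $C^{1+}$, is taut, and has no invariant transverse measure. The integral foliations of a family of expanding pairs form a family of $C^{1+}$ foliations.
\end{theorem}

Until the last step of the proof, we assume that the pair is smooth. The letter $C$ denotes constants that depend only on $V$, $Z$, a bound for the $C^{1+\nu}$ norms of $\alpha_\pm$, a lower bound for $f_\pm$, and the constants in \eqref{e:exp}. We fix an exponent $a\in(0,\nu]$, with $a<1$, for which $u$ is $a$-H\"older.

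We use finitely many smooth charts $(\zeta,z)\in\R^2\times\R$ in which $Z=\partial_z$. Around each of its points, a complete integral surface $L$ contains a \emph{plaque}, that is, a graph $z=F(\zeta)$ over a disk of fixed radius. Since $dF$ is the slope of $\lambda$, the $C^{1+a}$ norm of $F$ is at most $C$.

The field $X$ is tangent to $L$. On a plaque it becomes a planar vector field $Y(\zeta)$ of $C^{1+a}$ norm at most $C$. In particular, $\phi_t$ induces a flow on $L$. The form $\omega=i_Z\vol$ restricts to a $C^1$ area form on the plaque, and there $\gamma=i_Y\omega$ and $d\gamma=c\,\omega$. Since $\alpha_u-\alpha_\pm=O(|X|)$, we obtain
\begin{equation}\label{e:trace}
\operatorname{tr}DY=c+O(|X|)=f_++f_-+O(|X|).
\end{equation}

Let $L'$ be a second complete integral surface. The difference $h=F'-F$ between a plaque of $L'$ and a nearby plaque of $L$ does not depend on the chart. We call it a \emph{gap}, and regard it as a function on the plaque of $L$. As long as it stays small, a gap can be continued uniquely along paths in $L$, and along homotopies of paths. All paths below are Lipschitz.

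Let $\theta=-i_Z(d\alpha_-+u\,d\gamma)$. This $1$-form is $a$-H\"older, and $\theta(X)=\rho$ by \eqref{e:lie}. Write $\alpha_s=dz+G_s(\zeta,z)\,d\zeta$, and let $u$ and $u'$ be the values of $u$ on the two plaques. Then
\[
dh=-\big(G_{u'}(\zeta,F+h)-G_{u'}(\zeta,F)\big)\,d\zeta-(u'-u)\gamma ,
\]
and $|u'-u|\le C|h|^a$. So every vector $w$ tangent to $L$ satisfies
\begin{equation}\label{e:gap}
|dh(w)-h\,\theta(w)|\le C|h|^a\big(|\gamma(w)|+|h|\,|w|\big).
\end{equation}

\begin{lemma}\label{l:direct}
For every $K\ge1$ there are $K',H_0>0$ with the following property. Let $H\le H_0$, and let $\sigma$ be a path in $L$ from $p$ to $q$, of length at most $K$, with $\int_\sigma|\gamma|\le KH$. Then every gap with $|h(p)|\le H$ can be continued along $\sigma$, remains bounded by $K'H$, and satisfies
\[
\big|h(q)-e^{\int_\sigma\theta}h(p)\big|\le K'H^{1+a}.
\]
\end{lemma}

\begin{proof}
By \eqref{e:gap}, $|dh(w)|\le C(|\gamma(w)|+|h||w|)$. Gronwall's lemma bounds $|h|$ by a multiple of $H$. Insert this bound in \eqref{e:gap} and integrate the derivative of $e^{-\int\theta}h$ along $\sigma$.
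\end{proof}

We call a path \emph{null} if $\gamma$ vanishes on its velocity almost everywhere. Orbit segments are null. The lemma controls arbitrarily small gaps along null paths, but along other paths it only controls gaps that are large enough. To make this precise, define the \emph{size} of a path $\sigma$ of length $\ell$ by
\[
m(\sigma)=\ell\,\big(\ell+\max_\sigma|X|\big).
\]
Then $\ell\le m(\sigma)^{1/2}$ and $\int_\sigma|\gamma|\le C\,m(\sigma)$. The next lemma replaces a path by null paths and two paths of much smaller size.

\begin{lemma}\label{l:step}
For every $\eps\in(0,1)$ there are $K,m_0>0$ with the following property. For every path $\sigma$ in $L$ from $p$ to $q$, of size $m\le m_0$, there is a path
\[
\sigma'=n_0\,\sigma_1\,n_1\,\sigma_2\,n_2
\]
in $L$ from $p$ to $q$, of length at most $K$, in which the $n_i$ are null, and such that:
\begin{enumerate}
\item[\rm(a)] $m(\sigma_i)\le\eps\,m\min(1,N_i)$, where $\log N_i$ is the integral of $\theta$ over the part of $\sigma'$ that precedes $\sigma_i$;
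\item[\rm(b)] $|\int_{\sigma'}\theta-\int_\sigma\theta|\le Km^{a/2}$;
\item[\rm(c)] a gap with $|h(p)|\le m$ can be continued along $\sigma$ and along $\sigma'$, with the same result.
\end{enumerate}
\end{lemma}

\begin{proof}
We choose in turn a time $T$, a ratio $R$, a second time $T_1$, and finally $m_0$. The constants $C$ do not depend on these choices. Let $\ell>0$ be the length of $\sigma$.

\medskip\noindent
{\bf Case 1.} $|X(p)|\ge R\ell$.

Work in the plaque centered at $p_T=\phi_{-T}p$, and let $Y_0=Y(p_T)$. Since $Y$ is Lipschitz, there is a uniform $\eps_0\in(0,1)$ such that $|Y-Y_0|\le|Y_0|/10$ on the disk of radius $\eps_0|Y_0|$. Let $I$ be the diameter of this disk orthogonal to $Y_0$. The flow projects the concentric disk of radius $\eps_0|Y_0|/4$ to $I$, in time at most $1$ in absolute value, and this projection is $C$-Lipschitz.

The path $\phi_{-T}\sigma$ has length at most $e^{CT}\ell$, while $|X(p_T)|\ge e^{-CT}R\ell$. So, for $R$ large in terms of $T$, it lies in the smaller disk and projects to a path
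\[
\sigma_1(r)=\phi_{-\tau(r)}\sigma(r)\in I,\qquad \tau(0)=T,\quad|\tau-T|\le1,
\]
of length $\ell_1\le Ce^{CT}\ell\le|X(p_T)|$. Let $n_0$ and $n_1$ be the orbit segments joining the endpoints of $\sigma$ to those of $\sigma_1$. Let $\sigma_2$ and $n_2$ be constant.

Put $E=\exp\big(-\int_0^Tc(\phi_{-t}p)\,dt\big)$. If $m_0$ is small, the backward orbits of the points of $\sigma$ stay close to that of $p$ up to time $T$. Proposition~\ref{p:lambda}(a) and $\gamma(X)=0$ then give
\[
\int_{\sigma_1}|\gamma|\le CE\int_\sigma|\gamma|\le CEm .
\]
Along $I$, both $|X|$ and the value of $|\gamma|$ on a unit tangent vector are comparable to $|X(p_T)|$. Hence
\[
m(\sigma_1)\le C\ell_1|X(p_T)|\le C\int_{\sigma_1}|\gamma|\le CEm .
\]
Moreover $N_1=\exp\big(-\int_0^T\rho(\phi_{-t}p)\,dt\big)$. By \eqref{e:exp} and Proposition~\ref{p:lambda}(b), both $E$ and $E/N_1$ are at most $Ce^{-\delta T}$. We fix $T$ so that (a) holds, and then we fix $R$.

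Since $\rho$ is $a$-H\"older, its integrals along the backward orbits of $p$ and $q$ up to time $T$ differ by $O(\ell^a)$. The rest of the loop formed by $\sigma$ and $\sigma'$ has length $O(\ell)$. The implied constants depend on $T$, and this gives (b). For (c), apply Lemma~\ref{l:direct} along $\sigma$ and then along the orbits. It shows that the gap remains $O(m)$ throughout the homotopy $(r,t)\mapsto\phi_{-t\tau(r)}\sigma(r)$, $t\in[0,1]$.

\medskip\noindent
{\bf Case 2.} $|X(p)|<R\ell$.

Work in the plaque centered at $p$, magnified by the factor $1/\ell$. The path $\sigma$ now has length at most $C$, and the vector field becomes
\[
Y_\ell(\zeta)=\ell^{-1}Y(\ell\zeta)=B+A\zeta+e(\zeta),\qquad |B|\le CR,\quad|A|\le C.
\]
We write $o(1)$ for quantities that tend to $0$ with $m_0$ when $R$ and $T_1$ are fixed. On any fixed disk, the $C^1$ norm of $e$ is $o(1)$. By \eqref{e:trace}, we may assume that $\operatorname{tr}A\ge\delta$ for a uniform $\delta>0$.

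We shall construct a path $\sigma'$ whose magnified length is bounded in terms of $R$ and $T_1$. Its true length is then $O(\ell)$, so it stays in the plaque. This gives (b), (c) and $N_i\ge\frac12$. Since $m\ge\ell^2$, assertion (a) follows if the sizes of the $\sigma_i$, computed in the magnified plane with $Y_\ell$, can be made arbitrarily small by choosing $T_1$ and then $m_0$.

Suppose first that both eigenvalues of $A$ have real part at least $\delta/4$. Along $\sigma$, the differential of $\phi_{-T_1}$ is $e^{-T_1A}+o(1)$, of norm at most $Ce^{-\delta T_1/8}+o(1)$. It also carries $Y_\ell$ to itself. So $\sigma_1=\phi_{-T_1}\sigma$ has size at most $CRe^{-\delta T_1/4}+o(1)$, and we join it to $p$ and $q$ by orbit segments.

Otherwise, the eigenvalues are real and satisfy
\[
\mu_2<\delta/4,\qquad \mu_1>3\delta/4,\qquad \mu_1+\mu_2\ge\delta .
\]
After a linear change of coordinates of bounded distortion, and a translation by at most $CR$, we have
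\[
Y_\ell(x,y)=(B_1+\mu_2x,\ \mu_1y)+e(x,y).
\]
Cut $e$ off outside a disk large enough to contain the construction, so that its $C^1$ norm is $o(1)$ on the whole plane. Choose $y_0=o(1)$ with $\mu_1y_0>\sup|e|$. The field points out of the strip $\{|y|\le y_0\}$ along both boundary lines. Let $\Gamma$ be the set of points whose forward orbit stays in the strip.

The classical argument of Hadamard and Wa\.zewski shows that $\Gamma$ is a $1$-Lipschitz graph over the $x$-axis. Indeed, $\Gamma$ meets each vertical segment of the strip, because the points that leave through the top and through the bottom form disjoint nonempty open subsets of it. Next, suppose that the difference of two distinct orbits satisfies $|y-y'|\ge|x-x'|$ at some time. This inequality persists, since $\mu_1-\mu_2\ge\delta/2$, and $|y-y'|$ then grows exponentially. So the two orbits cannot both stay in the strip.

Since $\Gamma$ is forward invariant, the vector field is tangent to it wherever $\Gamma$ is differentiable. As $\gamma=i_Y\omega$, the arcs of $\Gamma$ in our disk are null, whatever zeros of $X$ they contain.

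Let $p_1=\phi_{-T_1}p$ and $q_1=\phi_{-T_1}q$. The path $\sigma'$ follows the orbit from $p$ to $p_1$, a vertical segment $\sigma_1$ to $\Gamma$, an arc of $\Gamma$, a vertical segment $\sigma_2$ to $q_1$, and the orbit from $q_1$ to $q$. The two segments have length at most $CRe^{-\mu_1T_1}+o(1)$. On them, $|Y_\ell|\le CR\max(1,e^{-\mu_2T_1})+o(1)$. Their sizes are therefore at most
\[
CR^2\max\big(e^{-\mu_1T_1},e^{-(\mu_1+\mu_2)T_1}\big)+o(1)\le CR^2e^{-3\delta T_1/4}+o(1).\qedhere
\]
\end{proof}

We now iterate the lemma.

\begin{proposition}\label{p:holonomy}
There are positive constants $m_0$, $H_0$, $\Lambda$ and $b$ with the following property. For every path $\sigma$ in a complete integral surface, from $p$ to $q$ and of size at most $m_0$, there is a number $\Theta(\sigma)$ with $|\Theta(\sigma)|\le\log2$ such that every gap with $|h(p)|\le H_0$ satisfies
\[
\big|h(q)-e^{\Theta(\sigma)}h(p)\big|\le\Lambda\,|h(p)|^{1+b}.
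\]
\end{proposition}

\begin{proof}
Apply Lemma~\ref{l:step} with $\eps^{a/4}=1/64$, and fix a path $\sigma'$ for every $\sigma$. The constants $K_1,K_2,K_3$ below depend on the resulting $K$. They are not affected when $m_0$ is decreased.

Define $\Theta_0(\sigma)=\int_\sigma\theta$ and
\[
\Theta_{k+1}(\sigma)=\sum_{i=0}^2\int_{n_i}\theta+\Theta_k(\sigma_1)+\Theta_k(\sigma_2).
\]
By (a) and (b), we have $|\Theta_{k+1}(\sigma)-\Theta_k(\sigma)|\le K(2\eps^{a/2})^k\,m(\sigma)^{a/2}$. So $\Theta_k$ converges to a limit $\Theta$, which satisfies
\begin{equation}\label{e:Theta}
\Theta(\sigma)=\sum_{i=0}^2\int_{n_i}\theta+\Theta(\sigma_1)+\Theta(\sigma_2),\qquad
\Big|\Theta(\sigma)-\int_\sigma\theta\Big|\le2K\,m(\sigma)^{a/2}.
\end{equation}
For $m_0$ small, both $|\Theta(\sigma)|$ and $|\Theta(\sigma)-\int_\sigma\theta|$ are at most $\log 2$.

Let $m=m(\sigma)$, and suppose that $|h(p)|\le H$ with $0<H\le H_0\le1$. If $H\ge m$, then Lemma~\ref{l:direct} and \eqref{e:Theta} give
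\begin{equation}\label{e:large}
\big|h(q)-e^{\Theta(\sigma)}h(p)\big|\le K_1H^{1+a/2}.
\end{equation}
We claim that, for suitable $\Lambda\ge K_1$ and $b\le a/4$,
\begin{equation}\label{e:small}
\big|h(q)-e^{\Theta(\sigma)}h(p)\big|\le\Lambda\,m^{a/4}H^{1+b}\qquad\text{whenever }2^{-k}m\le H\le m,
\end{equation}
for every $k\ge0$. The proposition follows by letting $H$ decrease to $|h(p)|$.

For $k=0$, the claim follows from \eqref{e:large}. Assume that it holds for $k$, and let $2^{-k-1}m\le H\le m$. By (c), we may compute $h(q)$ along $\sigma'$. Assign the multiplier $e^{\int_{n_i}\theta}$ to $n_i$ and the multiplier $e^{\Theta(\sigma_i)}$ to $\sigma_i$. For $0\le j\le5$, let $M_j$ be the product of the first $j$ multipliers, and let $h_j$ be the value of the gap after the first $j$ pieces. Then $M_5=e^{\Theta(\sigma)}$ and $K_2^{-1}\le M_j\le K_2$. Choose $b\le a/4$ so that $(2K_2)^b\le2$.

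Suppose that $|h_{j-1}|\le H'$, where $H'=2M_{j-1}H$. Note that $H'\le H_0$ if $m_0$ is small. We estimate
\[
d_j=\big|h_j/M_j-h_{j-1}/M_{j-1}\big| .
\]
If the $j$-th piece is null, or has size at most $H'$, then Lemma~\ref{l:direct} or \eqref{e:large} gives
\[
d_j\le K_3H^{1+a/2}\le K_3\,m^{a/4}H^{1+b}.
\]
Otherwise, the piece is some $\sigma_i$, of size $m'>H'$. By (a), we have $m'\le\eps m$ and $m'\le\eps mN_i\le2\eps mM_{j-1}$. Hence $H'/m'\ge H/(\eps m)\ge2^{-k}$, and the induction hypothesis applies. Since $M_{j-1}\le2M_j$, it gives
\[
d_j\le M_j^{-1}\Lambda\,(\eps m)^{a/4}(2M_{j-1}H)^{1+b}\le8\Lambda\,\eps^{a/4}m^{a/4}H^{1+b}=\tfrac18\Lambda\,m^{a/4}H^{1+b}.
\]

The second alternative occurs at most twice. Take $\Lambda=\max(K_1,20K_3)$. Then the five bounds add up to at most $\frac12\Lambda\,m^{a/4}H^{1+b}$. This is at most $H$ if $m_0$ is small, so the assumption $|h_{j-1}|\le2M_{j-1}H$ holds at each step in turn. Multiplying the sum by $M_5\le2$ gives \eqref{e:small} for $k+1$.
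\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Center a chart at a given point of $V$. For each small $z$, use Theorem~\ref{t:massoni} to choose a complete integral surface through $(0,z)$. Let $F(\cdot,z)$ be the function that defines its plaque. Over a disk of uniform radius, the radial paths in these plaques have size at most $m_0$. Proposition~\ref{p:holonomy} then gives
\[
\big|F(\zeta,z+h)-F(\zeta,z)-e^{\Theta(\zeta,z)}h\big|\le\Lambda|h|^{1+b}.
\]
Thus $\partial_zF$ exists and lies in $[\frac12,2]$. In particular $F$ is Lipschitz, so $\partial_\zeta F$, which is the slope of $\lambda$ at $(\zeta,F)$, is $a$-H\"older. The values of $\partial_zF$ at two points at distance $d$ can be compared through difference quotients of step $h=d^{1/2}$. They differ by at most $2\Lambda h^b+Cd/h$, which is $O(d^{b/2})$.

So $(\zeta,z)\mapsto(\zeta,F(\zeta,z))$ is a diffeomorphism of class $C^{1+b/2}$ onto a neighborhood of the given point, and it sends horizontal planes to integral surfaces of $\lambda$. Hence $\lambda$ is tangent to a $C^{1+b/2}$ foliation, and is uniquely integrable.

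All the constants above are uniform over smooth pairs that are bounded in $C^{1+\nu}$ and $C^1$-close to a given expanding pair. An expanding pair of class $C^{1+\nu}$ is a $C^1$ limit of such pairs. By Ascoli's theorem, a subsequence of the corresponding functions $F$ converges in $C^1$. The limit satisfies the same bounds, and its graphs are tangent to $\lambda$. This proves the result for pairs of class $C^{1+}$.

By unique integrability, the normalization $F(0,z)=z$ determines $F$. The same compactness argument therefore shows that $F$ varies continuously in $C^1$ in any family, with locally uniform H\"older bounds. The remaining assertions follow from Lemma~\ref{l:exact}.
\end{proof}

\begin{remark}
Some hypothesis on the pair is needed, even when $\Delta$ is empty \cite[Example 2.2.9]{ET}. One cannot replace $C^{1+}$ by $C^2$ either. Anosov flows with orientable invariant bundles give expanding pairs, for which $\lambda$ is the weak unstable bundle, and the weak foliations are in general not $C^2$~\cite{HK}.
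\end{remark}

\section{Foliations without invariant transverse measure}

A $C^{1+\kappa}$ foliation is locally given, in smooth coordinates, by graphs $z=F(\zeta,t)$, where $F$ is $C^{1+\kappa}$ and $\partial_tF>0$. We call it \emph{leafwise smooth} if all the derivatives of $F$ with respect to $\zeta$ exist and are $C^{1+\kappa}$. This property does not depend on the coordinates, and it implies that the tangent field is $C^{1+\kappa}$.

The next lemma is due to Zung~\cite{Zu} for $C^2$ foliations. We follow his construction, and check that it works in our regularity and in families.

\begin{lemma}\label{l:zung}
Let $\F$ be a leafwise smooth $C^{1+}$ foliation without invariant transverse measure. There are $C^{1+}$ forms $\alpha$ and $\beta$, with $\ker\alpha=T\F$, such that for all small $\eps>0$ the forms $\eta_\pm=\alpha\pm\eps\beta$ define a Liouville pair with $\lambda=T\F$. They can be chosen smooth if $\F$ is smooth, and they can be chosen in families.
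\end{lemma}

\begin{proof}
Let $\alpha$ be the equation of $T\F$ of norm $1$. Write $d\alpha=\varpi\wedge\alpha$, where $\varpi$ is a form on the leaves. Give the leaves the induced metric, with Laplacian $\Delta_\F$.

Deroin and Kleptsyn~\cite{DK} prove that if a codimension one foliation of a closed manifold has smooth leaves, is transversely $C^1$, and has no invariant transverse measure, then every harmonic measure $\mu$ has negative Lyapunov exponent. Up to a positive factor, this exponent is $\int\dv\varpi\,d\mu$ \cite{Ca,DK}.

Let $\mathcal A$ be the space of finite sums of functions that are smooth and compactly supported in foliation coordinates $(\zeta,t)$. A probability measure that vanishes on $\Delta_\F\mathcal A$ is harmonic. So the Hahn--Banach theorem gives $g\in\mathcal A$ with $\dv\varpi+\Delta_\F g<0$. Replacing $\alpha$ by $e^g\alpha$, we may assume that $\dv\varpi<0$.

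The leafwise form $\beta=-\!*\varpi$ then satisfies $d\beta>0$ and $\beta\wedge\varpi\ge0$ on the leaves. Hence
\begin{equation}\label{e:adapted}
[\alpha\wedge d\beta]>0,\qquad[\alpha\wedge d\beta+\beta\wedge d\alpha]>0 .
\end{equation}
These inequalities involve only the leafwise $1$-jet of $\beta$. They persist when $\beta$ is approximated by a sum of forms $\beta_i(\zeta,t)\,d\zeta_i$ with smooth, compactly supported coefficients. Such a sum is a $C^{1+}$ form on $V$.

We now have $[\eta_\pm\wedge d\eta_\pm]=\pm\eps[\alpha\wedge d\beta+\beta\wedge d\alpha]+O(\eps^2)$, and the left side of \eqref{e:liouville} equals $4\eps[\alpha\wedge d\beta]+O(\eps^2)$. So the pair is a Liouville pair for small $\eps$. Moreover
\begin{equation}\label{e:s}
\alpha/\alpha(Z)=\alpha_s,\qquad\text{where } s=\eta_+(Z)/(2\alpha(Z)),
\end{equation}
and $s$ is close to $\frac12$. Proposition~\ref{p:lambda}(c) gives $\lambda=\ker\alpha$.

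In a family, the choices of $g$ and $\beta$ extend to nearby parameters by means of the foliation coordinates. The condition on $g$ is convex. Once $\alpha$ is fixed, so is the condition \eqref{e:adapted} on $\beta$. We conclude with two partitions of unity on the parameter space.
\end{proof}

\begin{theorem}\label{t:converse}
A $C^{1+}$ foliation of $V$ is $C^{1+}$-isotopic to the integral foliation of a Liouville pair if and only if it has no invariant transverse measure. Every family of such foliations is isotopic to the family of integral foliations of a family of Liouville pairs. Up to homotopy, these pairs can be taken smooth.
\end{theorem}

In particular, two such foliations are homotopic, through $C^{1+}$ foliations without invariant transverse measure, if and only if they are isotopic to the integral foliations of two homotopic Liouville pairs. On a rational homology sphere, these statements cover all taut foliations of class $C^{1+}$.

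\begin{proof}
The condition is necessary by Theorem~\ref{t:main}. For the converse, by Lemma~\ref{l:zung}, it is enough to make a family leafwise smooth by an isotopy. For a single foliation, this kind of smoothing goes back to Hart~\cite{Ha}.

In a chart, let $\tilde F$ be the convolution of $F$, in the variable $\zeta$, with a smooth kernel of small support. All the derivatives of $\tilde F$ with respect to $\zeta$ are $C^{1+\kappa}$, and $\tilde F$ is $C^1$-close to $F$. Replace $F$ by $F+\chi(\tilde F-F)$, where $\chi$ is a cutoff function that is smooth in $(\zeta,t)$ and continuous in the parameter. Linear interpolation realizes this change by a $C^1$-small isotopy of class $C^{1+}$. The new foliation is leafwise smooth in the interior of $\{\chi=1\}$, and also at the values of $(\zeta,t)$ where the old one was. Finitely many such steps cover the product of $V$ with the parameter space.

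Finally, the contact conditions and \eqref{e:liouville} are $C^1$-open. So smoothing the forms $\eta_\pm$ is a homotopy of Liouville pairs, and Theorem~\ref{t:main} turns it into a homotopy of foliations.
\end{proof}

The same construction corrects forms that are only approximately integrable.

\begin{theorem}\label{t:stable}
Let $\F$ be a smooth foliation of $V$ without invariant transverse measure. There are an equation $\alpha^0$ of $T\F$, a convex $C^1$-neighborhood $\mathcal U$ of $\alpha^0$ in the space of smooth $1$-forms, and a constant $C$, with the following property. One can assign to each $\alpha\in\mathcal U$ a taut $C^{1+}$ foliation $\F(\alpha)$, in such a way that families are sent to families and
\[
\operatorname{dist}_{C^0}\big(T\F(\alpha),\ker\alpha\big)\le C\,\|\alpha\wedge d\alpha\|_\infty .
\]
In particular, every family of smooth plane fields that are integrable and sufficiently $C^1$-close to $T\F$ can be contracted to $\F$ through taut $C^{1+}$ foliations, whose tangent fields stay in any prescribed $C^0$-neighborhood of $T\F$.
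\end{theorem}

\begin{proof}
Take $\alpha^0$, $\beta$ and a small $\eps$ from Lemma~\ref{l:zung}. For $\alpha$ in a small $C^1$-ball $\mathcal U$ around $\alpha^0$, the forms $\alpha\pm\eps\beta$ still define a Liouville pair. Let $\F(\alpha)$ be its integral foliation, given by Theorem~\ref{t:main}. The estimate follows from \eqref{e:s} and Proposition~\ref{p:lambda}(c), whose constant is uniform on $\mathcal U$.

In particular, $T\F(\alpha)=\ker\alpha$ when $\alpha$ is integrable. A family of integrable plane fields close to $T\F$ has equations $\alpha^k\in\mathcal U$, normalized by $\alpha^k(Z)=\alpha^0(Z)$. The foliations $\F((1-t)\alpha^k+t\alpha^0)$, for $t\in[0,1]$, give the contraction.
\end{proof}

\noindent
{\bf Problem.} Are two expanding pairs with the same integral foliation always homotopic through expanding pairs? More generally, is integration a weak homotopy equivalence from expanding pairs to $C^{1+}$ foliations without invariant transverse measure?

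\end{document}
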